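\documentclass[11pt]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{dfn}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Bq}{\mathbb{B}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title[Projections and slices on Carnot groups]{Marstrand's projection and slicing theorems\\ on Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a Carnot group of arbitrary step and of homogeneous dimension $Q$. We prove that a Borel set of Hausdorff dimension $s>Q-1$ projects, along almost every horizontal direction, onto a set of positive measure, and that its sections by horizontal lines reach the dimension $s-Q+1$. The threshold $Q-1$ is optimal in every group. In particular, the part of a multifractal spectrum that lies above $Q-1$ can be read on horizontal lines. These results follow from a smoothing estimate: averaging over horizontal segments gains $\sigma$ horizontal derivatives for every $\sigma<1/2$, whatever the step. We also deduce a velocity averaging lemma, with the same gain, for all smooth H\"ormander vector fields.
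\end{abstract}

\maketitle

\section{Introduction}

In this article, we determine how large a subset of a Carnot group must be in order to be seen by horizontal lines. In $\R^d$, the answer is given by the theorems of Marstrand and Mattila \cite{Mar,Mat}: a set of dimension $s>d-1$ meets a positive measure of lines in almost every direction, and the sections reach the dimension $s-d+1$. This is what relates the dimension of the singularities of a function to one-dimensional observations. Seuret and Vigneron \cite{SV} developed multifractal analysis on Carnot groups. They pointed out that Marstrand's theorem does not carry over to the Heisenberg group in its Euclidean form, and they asked how functions look on affine subspaces.

Projections on Heisenberg groups were first studied systematically in \cite{BDFMT,BFMT}. On the first Heisenberg group, F\"assler and Orponen \cite{FO} and Harris \cite{Ha} identified the critical dimension by means of a duality between points and light rays and of Kakeya inequalities in $\R^3$. These tools are tied to that group, and we know of no such theorem in a group of step three or more. We treat all Carnot groups at once, by a different method.

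\smallskip
Let us fix the setting. A Carnot group $G$ is a simply connected Lie group whose Lie algebra is stratified:
$$\mathfrak g=\n_1\oplus\dots\oplus\n_\kappa,\qquad [\n_1,\n_j]=\n_{j+1},\qquad \n_{\kappa+1}=\{0\}.$$
We set $q=\dim\n_1$, $d=\dim\mathfrak g$ and $Q=\sum_j j\dim\n_j$, and we assume $q\ge2$, which only excludes $G=\R$. We identify $G$ with $\mathfrak g$ through the exponential map, and fix a scalar product for which the layers are orthogonal. The group law $\ast$ is polynomial, $x^{-1}=-x$, and the Lebesgue measure is a Haar measure. The Carnot--Carath\'eodory distance is written $\delta(x,y)=\|x^{-1}\ast y\|$. The associated Hausdorff measures and dimension are $\cH^s$ and $\dim_H$, so that $\dim_HG=Q$. The Euclidean Hausdorff dimension is $\dim_E$, and $|\cdot|$ denotes Euclidean norms and Lebesgue measures.

\begin{dfn}
Let $\Sp$ be the unit sphere of $\n_1$. For $e\in\Sp$, the vertical subgroup $W_e$ is the hyperplane $e^\perp\subset\mathfrak g$, and the vertical projection $P_e:G\to W_e$ is
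$$P_e(x)=x\ast(-\langle x,e\rangle e).$$
Its fibers are the horizontal lines $L_{e,w}=\{w\ast te:t\in\R\}$, $w\in W_e$.
\end{dfn}

Lines are the only nontrivial horizontal subgroups that exist in every Carnot group. The maps $P_e$ are in general not Lipschitz. Moreover they depend on $q-1$ parameters only, while $d$ and $Q$ may be arbitrarily large even when $q=2$. Nevertheless, the critical codimension is always the Euclidean one.

\begin{thm}\label{thproj}
Let $A$ be a Borel subset of a Carnot group $G$.
\begin{itemize}
\item If $\dim_HA>Q-1$, then $|P_e(A)|>0$ for almost every $e\in\Sp$.
\item If $\dim_HA\le Q-1$, then $\dim_EP_e(A)\ge\dim_HA-(Q-d)$ for almost every $e\in\Sp$.
\end{itemize}
\end{thm}

The threshold cannot be lowered, since all the projections of a set of dimension less than $Q-1$ are negligible (Lemma~\ref{lemupper}). The second bound is optimal for dimensions in $[Q-q,Q-1]$, as shown by the sets $A_0\times\n_2\times\dots\times\n_\kappa$ with $A_0\subset\n_1$ Ahlfors regular.

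\begin{thm}\label{thslice}
Let $A\subset G$ be a Borel set with $s=\dim_HA>Q-1$. For almost every $e\in\Sp$,
\begin{equation}\label{esssup}
\operatorname*{ess\,sup}_{w\in W_e}\ \dim_H(A\cap L_{e,w})=s-Q+1.
\end{equation}
If $0<\cH^s(A)<\infty$, then for almost every $e$ the value $s-Q+1$ is taken on a set of $w$ of positive measure, and it is taken at $w=P_e(x)$ for $\cH^s$-almost every $x\in A$.
\end{thm}

On the first Heisenberg group, the first item of Theorem~\ref{thproj} and Theorem~\ref{thslice} are due to Harris \cite{Ha}, and the second item to F\"assler and Orponen \cite{FO}.

\smallskip
As in \cite{SV}, let $h_f(x)$ be the supremum of the $h>0$ such that $|f(x\ast y)-P(y)|\le C\|y\|^h$ near $y=0$, for some polynomial $P$ of homogeneous degree less than $h$ (with $\sup\emptyset=0$). Put $E_f(h)=\{x:h_f(x)=h\}$ and $d_f(h)=\dim_HE_f(h)$. The next statement requires no genericity.

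\begin{cor}\label{cormf}
Let $f:G\to\R$ be continuous and $h\ge0$. If $d_f(h)<Q-1$, then in every direction almost every horizontal line avoids $E_f(h)$. If $d_f(h)>Q-1$, then for almost every $e\in\Sp$,
$$d_f(h)=Q-1+\operatorname*{ess\,sup}_{w\in W_e}\ \dim_H(E_f(h)\cap L_{e,w}).$$
\end{cor}

All these results come from one inequality. Let $\Bq$ be the unit ball of $\n_1\simeq\R^q$, and put
$$R_gf(x)=f(x\ast g),\qquad \cA_vf=\int_0^1R_{tv}f\,dt,\qquad \cN(f)=\Big(\int_{\Bq}\|\cA_vf\|_2^2\,dv\Big)^{1/2}.$$

\begin{thm}\label{thsmooth}
For every Carnot group $G$ and every $0<\sigma<1/2$, there is $C>0$ such that
$$\forall f\in L^2(G),\quad\forall g\in G,\qquad \cN(f-R_gf)\le C\,\|g\|^\sigma\,\|f\|_2 .$$
\end{thm}

No exponent $\sigma>1/2$ is possible, since it would lower the threshold in Theorem~\ref{thproj}. The general theory of Radon transforms \cite{Ch85,CNSW} provides some small exponent depending on the group. The point here is that the exponent does not deteriorate with the step. For this reason, it can be transferred to vector fields with no group structure.

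\begin{thm}\label{thhorm}
Let $X_1,\dots,X_q$ be smooth real vector fields on an open set $\Omega\subset\R^n$, whose commutators of length at most $\kappa$ span $\R^n$ at every point. Assume that $u(x,v)$ and $v\cdot Xu=\sum_iv_iX_iu$ belong to $L^2(\Omega\times\Bq)$. Let $\chi\in C_c^\infty(\Omega)$ and $\bar u=\chi\int_\Bq u(\cdot,v)\,dv$. Then, for every $0<\sigma<1/2$, one has $\bar u\in H^{\sigma/\kappa}(\R^n)$ and, for small $t$,
$$\|\bar u\circ e^{tX_i}-\bar u\|_2\le C\,|t|^\sigma\big(\|u\|_2+\|v\cdot Xu\|_2\big),\qquad 1\le i\le q,$$
where $C$ does not depend on $u$.
\end{thm}

For $X_i=\partial_i$, this is the averaging lemma of Golse, Lions, Perthame and Sentis \cite{GLPS} without its endpoint $\sigma=1/2$.

\smallskip
Let us describe the proof of Theorem~\ref{thsmooth}, which does not use the Fourier transform on $G$. We test the X-ray transform on \emph{atoms} $\one_Ee^{i\varphi}$, where $E$ and $\varphi$ are semialgebraic. The image of an atom is an exact superposition of atoms, which only live where the old and the new phases resonate. This is a version with parameters of the stationary set method of Basu, Guo, Zhang and Zorin-Kranich \cite{BGZZ}; links between oscillatory and sublevel set operators also appear in \cite{CCW}. A large resonance set forces the phase to be almost constant in a direction transverse to the lines. We prove this by a variant of the method of refinements of Christ \cite{Ch98} and Tao and Wright \cite{TW}. Since atoms are sent to superpositions of atoms, the resulting estimate can be iterated, and the spectral theorem converts it into an $L^2$ bound.

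Section~\ref{secdef} gathers the facts that we need. The estimate for atoms is proved in Section~\ref{secatoms}, and Theorem~\ref{thsmooth} in Section~\ref{secsmooth}. Projections and slices are treated in Section~\ref{secproj}. Section~\ref{sechorm} contains the proof of Theorem~\ref{thhorm}.

One question is left open. Is it true that $\dim_HP_e(A)\ge\dim_HA$ for almost every $e$ when $\dim_HA\le Q-1$? We show in Section~\ref{secopen} that a positive answer, even for groups of step two only, would imply the Kakeya conjecture for the Minkowski dimension in all dimensions.

\section{Definitions and recalls}\label{secdef}

\subsection{Horizontal coordinates and words}
The ball $\cB(x,r)$ has measure $cr^Q$, and dilations are written $\lambda\circ x$. One has $\|v\|=|v|$ for $v\in\n_1$ and $|\langle x,e\rangle|\le\|x\|$ for $e\in\Sp$. On bounded sets, $|x|\lesssim\|x\|\lesssim|x|^{1/\kappa}$. Since conjugation by $g$ is the linear map $\operatorname{Ad}_g$, it follows that
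\begin{equation}\label{conj}
\|g\ast\gamma\ast g^{-1}\|\lesssim\|\gamma\|^{1/\kappa}\qquad\text{if }\|g\|,\|\gamma\|\le1.
\end{equation}
The group law is triangular with respect to the layers. Hence, if $v\in\n_1$ and $\langle v,e\rangle>0$, the maps $(w,t)\mapsto w\ast tv$ and $(w,t)\mapsto tv\ast w$ are bijections from $W_e\times\R$ onto $G$, with constant Jacobian $\langle v,e\rangle$.

We use two forms of Chow's theorem. First, every $g\in G$ is a product of a bounded number of elements of $\n_1$ of norm $\lesssim\|g\|$, see \cite[Lemma~1.40]{FS}. Second, there are an integer $N$ and numbers $c_1,\dots,c_{2N}\in[-1,1]$, depending only on $\kappa$, such that
\begin{equation}\label{word}
\forall U,V\in\mathfrak g,\qquad V=c_1U\ast c_2(U+V)\ast\dots\ast c_{2N-1}U\ast c_{2N}(U+V).
\end{equation}
Indeed, it suffices to check this in the free nilpotent group of step $\kappa$ with generators $U,V$. That group is generated by the one-parameter subgroups $\R U$ and $\R(U+V)$. One obtains $|c_i|\le1$ by splitting factors and inserting trivial ones.

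\subsection{Hausdorff dimension and energies}
The $u$-energy of a finite measure $\mu$ on $G$ is
$$I_u(\mu)=\iint\delta(x,y)^{-u}\,d\mu(x)\,d\mu(y).$$
By Frostman's lemma in metric spaces \cite{How}, if $A$ is Borel and $0<u<\dim_HA$, some compact subset of $A$ carries a probability measure of finite $u$-energy. The upper bounds in our theorems are elementary.

\begin{lemma}\label{lemupper}
Let $s\ge Q-1$ and $\cH^s(A)=0$. For every $e\in\Sp$, one has $\cH^{s-Q+1}(A\cap L_{e,w})=0$ for almost every $w$. When $s=Q-1$, this means that $|P_e(A)|=0$.
\end{lemma}

\begin{proof}
A horizontal line that meets $\cB(x,r)$ has length at least $2r$ inside $\cB(x,2r)$. Thus $|P_e(\cB(x,r))|\lesssim r^{Q-1}$. For each $j$, cover $A$ by balls $\cB_{i,j}$ whose radii satisfy $\sum_ir_{i,j}^s\le2^{-j}$. The function $\sum_{i,j}r_{i,j}^{s-Q+1}\one_{P_e(\cB_{i,j})}$ is integrable, and the conclusion holds wherever it is finite.
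\end{proof}

\subsection{Semialgebraic sets}
A subset of a Euclidean space has \emph{complexity at most $D$} if it is a Boolean combination of at most $D$ polynomial inequalities of degree at most $D$. The size of the coefficients is not restricted. The complexity of a function is that of its graph. We need only two facts, see \cite{BPR}.
\begin{itemize}
\item[(S1)] (Tarski--Seidenberg.) A set defined from sets of bounded complexity by a first order formula of bounded length, with arbitrary real parameters, has bounded complexity.
\item[(S2)] A subset of $\R$ of bounded complexity is the union of a bounded number of intervals, possibly reduced to points.
\end{itemize}

\section{The X-ray transform of oscillating atoms}\label{secatoms}

Throughout this section, $X$ and $Y$ are linearly independent vectors of $\n_1$. Implicit constants and bounds on complexities depend only on $G$ and on the complexity of the data. In particular, they do not depend on $X$, $Y$ or any other real parameter.

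\subsection{Points, lines and atoms}
Choose $e\in\Sp$ with $\langle Y,e\rangle=0$ and $\langle X,e\rangle>0$, and put $\vartheta(x)=\langle x,e\rangle/\langle X,e\rangle$. The spaces of points, of lines and of incidences are
$$\cP=\{x\in G:0\le\vartheta(x)\le1\},\qquad\cL=W_e\times[0,1],\qquad\cI=\cP\times[0,1].$$
They carry the measures $dx$, $\langle X,e\rangle\,dw\,db$ and $dx\,db$, all denoted by $|\cdot|$. Each $(x,b)\in\cI$ can be written uniquely as
$$(x,b)=\big(w\ast t(X+bY),\,b\big),\qquad(w,b)\in\cL,\quad t=\vartheta(x)\in[0,1].$$
This identifies $\cI$ with $\cL\times[0,1]$, polynomially and preserving the measure. We set $\pi(x,b)=x$ and $\pi'(x,b)=(w,b)$. The fibers of $\pi$ and $\pi'$ are parametrized by $b$ and by $t$ respectively, and have length $1$. The X-ray transform $T:L^2(\cP)\to L^2(\cL)$ and its adjoint are the contractions
$$Tf(w,b)=\int_0^1f\big(w\ast t(X+bY)\big)\,dt,\qquad T^*g(x)=\int_0^1g\big(\pi'(x,b)\big)\,db.$$

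\begin{dfn}
An atom on $\cP$ (or on $\cL$) is a pair $(E,\varphi)$, where $E$ is a bounded semialgebraic subset and $\varphi:E\to\R$ is semialgebraic. We write it as the function $f=\one_Ee^{i\varphi}$, so that $\|f\|_2^2=|E|$. Its complexity is that of $\varphi$.

The resonance set of an atom $f=\one_Ee^{i\varphi}$ on $\cP$ and an atom $g=\one_Fe^{i\psi}$ on $\cL$ is
$$\Sigma(f,g)=\big\{z\in\pi^{-1}(E)\cap\pi'^{-1}(F):\ |\varphi(\pi z)-\psi(\pi'z)|\le3\big\}.$$
\end{dfn}

Since the fibers have length $1$,
\begin{equation}\label{trivial}
|\Sigma(f,g)|\le\min\big(\|f\|_2^2,\|g\|_2^2\big).
\end{equation}

\subsection{Decomposition of the image of an atom}

\begin{lemma}\label{lemstat}
Let $g$ be an atom on $\cL$ of bounded complexity. Then
\begin{equation}\label{superpos}
T^*g=\frac1{2\sin1}\int_0^1\sum_{l=1}^Lf_{l,\lambda}\,d\lambda,
\end{equation}
where $L$ is bounded and the $f_{l,\lambda}$ are atoms on $\cP$ of bounded complexity, depending semialgebraically on $\lambda$, with the following property: whenever $f_{l,\lambda}(x)\ne0$, the set $\Sigma(f_{l,\lambda},g)\cap\pi^{-1}(x)$ has length at least $\lambda$.

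The same holds for $T$, after exchanging the roles of $(\cP,\pi)$ and $(\cL,\pi')$.
\end{lemma}

\begin{proof}
Write $g=\one_Fe^{i\psi}$. For $x\in\cP$ and $c\in\R$, let
$$m(x,c)=\big|\{b\in[0,1]:\ \pi'(x,b)\in F,\ |\psi(\pi'(x,b))-c|\le1\}\big|.$$
By (S2), this is the sum of the lengths of a bounded number of intervals. By (S1), their endpoints, and hence $m$, are semialgebraic functions of bounded complexity. Also $0\le m\le1$ and $\int m(x,c)\,dc\le2$. Fubini's theorem, applied twice, gives
$$2\sin1\cdot T^*g(x)=\int_\R m(x,c)e^{ic}\,dc=\int_0^1\Big(\int_{\{c\,:\,m(x,c)>\lambda\}}e^{ic}\,dc\Big)d\lambda.$$
For $\lambda>0$, the set $\{c:m(x,c)>\lambda\}$ has finite measure and a bounded number of components. A component with endpoints $\alpha\le\beta$ contributes $e^{i(\alpha+\pi/2)}+e^{i(\beta-\pi/2)}$ to the inner integral. Number the components from left to right. Each of these two terms is then an atom of bounded complexity, carried by the set of $x$ for which the component with the given number exists. This proves \eqref{superpos}.

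Let $\theta$ be the phase of one of these atoms at $x$. Since $\pi/2<2$, there is $c$ with $|c-\theta|\le2$ and $m(x,c)>\lambda$. The parameters $b$ counted by $m(x,c)$ satisfy $|\psi(\pi'(x,b))-\theta|\le3$, as required. The proof for $T$ is identical, with $t$ in place of $b$.
\end{proof}

\subsection{Upper bound for the resonance set}

\begin{dfn}
Let $r>0$. An atom $\one_Ee^{i\varphi}$ on $\cP$ is $r$-incoherent if, for every $\ell$ with $r\le\ell\le1$ and every segment $\{x\ast uY:0\le u\le\ell\}$ contained in $E$, the oscillation of $\varphi$ on that segment is at least $\ell/r$.
\end{dfn}

Thus either the support is thin in the direction $Y$, or the phase varies quickly in that direction. The condition is void for $r>1$. It is preserved by restriction to a semialgebraic subset and by the translations $R_{uY}$.

\begin{lemma}\label{lemres}
Let $f$ and $g$ be atoms of bounded complexity on $\cP$ and $\cL$. If $f$ is $r$-incoherent, then
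$$|\Sigma(f,g)|\lesssim r^{1/2}\,\|f\|_2\,\|g\|_2.$$
\end{lemma}

\begin{proof}
Write $f=\one_Ee^{i\varphi}$ and $g=\one_Fe^{i\psi}$. Put $\ell=(24N+1)r$, with $N$ as in \eqref{word}. By \eqref{trivial}, we may assume that $\ell\le1$ and that $f$ and $g$ have nonzero norms. Let
$$\rho=\ell^{1/2}\,\|f\|_2/\|g\|_2,\qquad\rho'=\ell^{1/2}\,\|g\|_2/\|f\|_2,$$
so that $\rho\rho'=\ell$. Consider two kinds of moves in $G\times\R$:
$$(x,b)\mapsto\big(x\ast t(X+bY),b\big),\quad|t|\le\rho;\qquad\qquad(x,b)\mapsto(x,b+u),\quad|u|\le\rho'.$$
We call them slides and turns. Let $\Sigma_0=\Sigma(f,g)$, and let $\Sigma_{j+1}$ be the set of points of $\Sigma_j$ that stay in $\Sigma_j$ under every slide and every turn. For $j\le4N$, these sets have bounded complexity by (S1).

By (S2), $\Sigma_j$ meets each fiber of $\pi'$ in a bounded number of intervals. A point that can leave $\Sigma_j$ by a slide lies within $\rho$ of one of their endpoints. As $\pi'(\Sigma_j)\subset F$, such points form a set of measure $\lesssim\rho|F|$. Likewise, the points that can leave by a turn form a set of measure $\lesssim\rho'|E|$. Therefore
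$$|\Sigma_0\setminus\Sigma_{4N}|\lesssim\rho|F|+\rho'|E|=2\ell^{1/2}\|f\|_2\|g\|_2.$$

It remains to prove that $\Sigma_{4N}$ is empty. Suppose that $(x,b)\in\Sigma_{4N}$. Every sequence of at most $4N$ moves starting at $(x,b)$ stays in $\Sigma_0$. Given $u\in[0,\rho']$, slide by $c_1\rho$, turn by $u$, slide by $c_2\rho$, turn by $-u$, and continue in this way up to $c_{2N}$. By \eqref{word} with $U=\rho(X+bY)$ and $V=\rho uY$, we arrive at $(x\ast\rho uY,b)$. A turn does not change $\varphi\circ\pi$. A slide does not change $\psi\circ\pi'$, so it changes $\varphi\circ\pi$ by at most $6$. Hence
$$x\ast\rho uY\in E\qquad\text{and}\qquad|\varphi(x\ast\rho uY)-\varphi(x)|\le12N.$$
Thus $E$ contains a segment of parameter length $\ell$ on which the oscillation of $\varphi$ is at most $24N<\ell/r$. This contradicts the incoherence of $f$.
\end{proof}

\subsection{From lines to points and back}
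Fix $0<h\le1/4$ and put $\Lambda=\log(1/h)$. Since $\vartheta(Y)=0$, the operator $R=R_{hY}$ is unitary on $L^2(\cP)$. Define
$$B=T(I-R),\qquad H=BB^*=T(I-R)T^*+T(I-R^{-1})T^*.$$
For $\Phi\in L^2(\cL)$, let $[\Phi]_D$ be the smallest constant such that $|\langle g,\Phi\rangle|\le[\Phi]_D\|g\|_2$ for all atoms $g$ of complexity at most $D$. Clearly $[\Phi]_D\le\|\Phi\|_2$.

\begin{prop}\label{propH}
For every $D$, there are $D'$ and $C$, depending only on $D$ and $G$, such that
$$\forall\Phi\in L^2(\cL),\qquad[H\Phi]_D\le C\,h\Lambda^3\,[\Phi]_{D'}.$$
\end{prop}

\begin{proof}
All the atoms below have complexity bounded in terms of $D$, and $D'$ denotes a common bound. All the superpositions have bounded measurable integrands with bounded supports, so Fubini's theorem applies. For $h\le r\le2$, put
$$\omega_r(\lambda)=\min\big(r^{1/2}\lambda^{-1},\lambda^{-1/2}\big),\qquad\text{so that}\qquad\int_0^1\omega_r(\lambda)\,d\lambda\lesssim r^{1/2}\Lambda.$$

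\smallskip\noindent\emph{Step 1: two gains.}
Let $f'$ be an $r$-incoherent atom on $\cP$, and let $g_{l,\lambda}$ be the atoms given by Lemma~\ref{lemstat} for $Tf'$. That lemma, Lemma~\ref{lemres} and \eqref{trivial} yield
$$\lambda\|g_{l,\lambda}\|_2^2\le|\Sigma(f',g_{l,\lambda})|\lesssim\min\big(r^{1/2}\|f'\|_2\|g_{l,\lambda}\|_2,\ \|f'\|_2^2\big).$$
Thus $\|g_{l,\lambda}\|_2\lesssim\omega_r(\lambda)\|f'\|_2$. Integrating in $\lambda$,
\begin{equation}\label{gain1}
|\langle Tf',\Phi\rangle|\lesssim r^{1/2}\Lambda\,\|f'\|_2\,[\Phi]_{D'}.
\end{equation}
Now fix an atom $g$ on $\cL$ of complexity at most $D$, and let $f=f_{l,\lambda}=\one_Ee^{i\varphi}$ be one of the atoms in \eqref{superpos}. The property stated in Lemma~\ref{lemstat} passes to restrictions of $f$. So the same argument shows that, for $E'\subset E$ of bounded complexity,
\begin{equation}\label{gain2}
f\one_{E'}\text{ is $r$-incoherent}\quad\Longrightarrow\quad\|f\one_{E'}\|_2\lesssim\omega_r(\lambda)\,\|g\|_2.
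\end{equation}

\smallskip\noindent\emph{Step 2: decomposition of $f-Rf$.}
Write $x^\pm=x\ast(\pm hY)$, and $\Delta(x)=\varphi(x^+)-\varphi(x)$ when $x,x^+\in E$. Let
$$E_0=\{x\in E:x^+\in E,\ |\Delta(x)|\le1\},\qquad E_0^+=\{x^+:x\in E_0\}.$$
Then
\begin{equation}\label{threeterms}
f-Rf=f\one_{E\setminus E_0}-R\big(f\one_{E\setminus E_0^+}\big)+f\one_{E_0}\,(1-e^{i\Delta}).
\end{equation}
Suppose that $r\ge h$ and that $\Delta>2h/r$ on a set $E'$, or $\Delta<-2h/r$ on $E'$. Then $f\one_{E'}$ is $r$-incoherent, because a segment of parameter length $\ell\ge r$ contains at least $\ell/(2h)$ consecutive steps of length $h$.

Split $E\setminus E_0$ into the three sets where $x^+\notin E$, where $\Delta>1$ and where $\Delta<-1$. The first contains no segment of parameter length $h$. Hence the restriction of $f$ to each of them is $2h$-incoherent. The set $E\setminus E_0^+$ splits in the same way, using $x^-$ and $\varphi(x)-\varphi(x^-)$.

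Let $r_*$ be the number of the form $2^jh$ that lies in $(1,2]$. Split $E_0$ into the sets
$$\{2h/r<\pm\Delta\le4h/r\},\quad r=4h,8h,\dots,r_*/2,\qquad\text{and}\qquad\{|\Delta|\le4h/r\},\quad r=r_*.$$
If $E'$ is one of them, then $f\one_{E'}$ is $r$-incoherent for the corresponding $r$, and
$$f\one_{E'}(1-e^{i\Delta})=-i\int_0^{4h/r}\Big(e^{iu}f\one_{E'\cap\{\Delta>u\}}-e^{-iu}f\one_{E'\cap\{\Delta<-u\}}\Big)\,du.$$

\smallskip\noindent\emph{Step 3: conclusion.}
We have written \eqref{threeterms} as a sum of $O(\Lambda)$ terms. Each term is attached to a scale $r\in[2h,2]$. It is a superposition, of total mass $\lesssim h/r$, of $r$-incoherent restrictions of $f$ or of their images by $R$. By \eqref{gain1} and \eqref{gain2}, its contribution to $|\langle T(f-Rf),\Phi\rangle|$ is
$$\lesssim\frac hr\cdot r^{1/2}\Lambda\cdot\omega_r(\lambda)\,\|g\|_2\,[\Phi]_{D'}.$$
Its integral in $\lambda$ is $\lesssim h\Lambda^2\|g\|_2[\Phi]_{D'}$, whatever the value of $r$. Summing over the scales and over $l$, we get
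$$|\langle T(I-R)T^*g,\Phi\rangle|\lesssim h\Lambda^3\|g\|_2[\Phi]_{D'}.$$
The term with $R^{-1}$ is treated by exchanging $x^+$ and $x^-$. Since $H$ is self-adjoint, the proposition follows.
\end{proof}

\section{The gain of half a derivative: Theorem~\ref{thsmooth}}\label{secsmooth}

Let $K\subset\cB(0,1)$ be a Euclidean ball centered at the origin, and $K_r=r\circ K$. Note that $K_r^{-1}=K_r$. For a function or a measure $f$, define
$$M_rf(x)=\frac1{|K_r|}\int_{x\ast K_r}f.$$
On functions, $M_r$ is the average of the $R_\gamma$ over $\gamma\in K_r$. We first treat mollified functions, with an arbitrarily small loss in $r$.

\subsection{Mollified functions}

\begin{lemma}\label{lemmoll}
Let $0<\sigma<1/2$ and $\ep>0$. Let $f=R_\gamma M_rf_0$, where $\gamma\in G$, $0<r\le1$ and $\|f_0\|_1,\|f_0\|_2\le1$. Then, with a constant depending only on $G$, $\sigma$ and $\ep$,
$$\forall g\in G,\qquad\cN(f-R_gf)\lesssim\|g\|^\sigma r^{-\ep}.$$
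\end{lemma}

\begin{proof}
We keep the notation of Section~\ref{secatoms} and fix an integer $m$, on which constants may depend. Applying Proposition~\ref{propH} $m$ times gives $[H^m\Phi]_D\lesssim(h\Lambda^3)^m\|\Phi\|_2$. By duality,
$$\|H^m\one_F\|_2\lesssim(h\Lambda^3)^m|F|^{1/2}$$
for every bounded set $F\subset\cL$ of bounded complexity. If $E\subset\cP$ is bounded and of bounded complexity, then $T\one_E=\int_0^1\one_{F_t}\,dt$, where $F_t=\{(w,b):w\ast t(X+bY)\in E\}$ and $\int_0^1|F_t|\,dt=|E|$. The same applies to $R\one_E$. Hence
\begin{equation}\label{HmB}
\|H^mB\one_E\|_2\lesssim(h\Lambda^3)^m|E|^{1/2}.
\end{equation}

For $a\in\R$, let $f^a$ be the restriction to $\cP$ of $x\mapsto f(aX\ast x)$. One has
$$f^a=\frac1{|K_r|}\int_Gf_0(y)\,\one_{E_{a,y}}\,dy,\qquad E_{a,y}=\cP\cap\big((-aX)\ast y\ast K_r\ast\gamma^{-1}\big).$$
The sets $E_{a,y}$ have bounded complexity, and $\int|E_{a,y}|\,da=|K_r|$. By Minkowski's inequality, the quantity $\nu(a)=|K_r|^{-1}\int|f_0(y)|\,|E_{a,y}|^{1/2}dy$ satisfies
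$$\|f^a\|_2\le\nu(a),\qquad\int_\R\nu(a)^2\,da\le|K_r|^{-1}\lesssim r^{-Q}.$$
Apply Jensen's inequality to the spectral measure of $B^*B$, and then use \eqref{HmB}:
\begin{align*}
\|Bf^a\|_2^{2m+2}&\le\|f^a\|_2^{2m}\,\langle(B^*B)^{m+1}f^a,f^a\rangle\\
&=\|f^a\|_2^{2m}\,\langle H^mBf^a,Bf^a\rangle\lesssim\|f^a\|_2^{2m}\,(h\Lambda^3)^m\,\nu(a)^2.
\end{align*}
Now $Bf^a(w,b)=\cA_{X+bY}(f-R_{hY}f)(aX\ast w)$, and $\int\|f^a\|_2^2\,da=\|f\|_2^2\le1$. H\"older's inequality in $a$ therefore gives
\begin{equation}\label{segment}
\int_0^1\|\cA_{X+bY}(f-R_{hY}f)\|_2^2\,db=\int_\R\|Bf^a\|_2^2\,da\lesssim(h\Lambda^3)^{\frac m{m+1}}\,r^{-\frac Q{m+1}}.
\end{equation}
For $m$ large, the right-hand side is $\lesssim h^{2\sigma}r^{-2\ep}$, uniformly in $X$ and $Y$. Take $Y\in\Sp$ and integrate \eqref{segment} over $|X|\le2$. This proves the lemma for $g=hY$ with $h\le1/4$. For $h>1/4$ it is trivial, since $\cN(\cdot)\lesssim\|\cdot\|_2$.

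Finally, write an arbitrary $g$ as $g_1\ast\dots\ast g_p$, with $p$ bounded, $g_i\in\n_1$ and $|g_i|\lesssim\|g\|$. Then
$$f-R_gf=\sum_{i=1}^p(I-R_{g_i})\,R_{g_{i+1}\ast\dots\ast g_p}f,$$
and every right translate of $f$ satisfies the hypothesis of the lemma.
\end{proof}

\subsection{General functions}
We may assume $0<\|g\|\le1$. The operator $\cA_v(I-R_g)$ moves supports by a distance at most $2$. Partition $G$ into Borel sets contained in unit balls with $1$-separated centers. By bounded overlap, it suffices to treat a function $f$ supported in one unit ball. Then $\|f\|_1\lesssim\|f\|_2$, so it is enough to prove $\cN(f-R_gf)\lesssim\|g\|^\sigma$ when $\|f\|_1,\|f\|_2\le1$.

Let $j_0\ge0$ be such that $2^{-j_0}\le\|g\|^{2\kappa}<2^{1-j_0}$. For $j_0\le j\le J$, put $f_j=M_{2^{-j}}M_{2^{-j-1}}\cdots M_{2^{-J}}f$. Then
\begin{equation}\label{telescope}
f_J=f_{j_0}+\sum_{j=j_0}^{J-1}\frac1{|K_{2^{-j}}|}\int_{K_{2^{-j}}}(I-R_\gamma)f_{j+1}\,d\gamma.
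\end{equation}
We apply $I-R_g$ to this identity and observe that
$$(I-R_g)(I-R_\gamma)=(I-R_\gamma)-(I-R_{g\ast\gamma\ast g^{-1}})R_g.$$
Take $0<\ep\le1/(4\kappa+4)$, so that $(1/2-\ep)/\kappa-\ep\ge1/(4\kappa)$. Lemma~\ref{lemmoll} with the exponent $1/2-\ep$, together with \eqref{conj}, gives
$$\cN(f_J-R_gf_J)\lesssim\|g\|^{1/2-\ep}\,2^{\ep j_0}+\sum_{j\ge j_0}2^{-j/(4\kappa)}\lesssim\|g\|^{1/2-(2\kappa+1)\ep}.$$
As $J\to\infty$, $f_J=M_{2^{-J}}f$ tends to $f$ in $L^2(G)$. Since $\ep$ is arbitrarily small, Theorem~\ref{thsmooth} is proved.\qed

\section{Projections and slices: Theorems~\ref{thproj} and~\ref{thslice}}\label{secproj}

\subsection{Projections of measures of finite energy}
We write $P_e\mu$ for the image of $\mu$ by $P_e$, and $\|P_e\mu\|_2$ for the $L^2$ norm of its density, which is infinite if there is no density.

\begin{prop}\label{propenergy}
Let $u>Q-1$. For every finite measure $\mu$ supported in $\cB(0,1)$,
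$$\int_\Sp\|P_e\mu\|_2^2\,de\le C_u\,I_u(\mu).$$
\end{prop}

\begin{proof}
The projections commute with dilations, so we may assume that $\mu$ is supported in $\cB(0,1/16)$. For a function $F$ supported in $\cB(0,1/8)$, the density of $P_e(F\,dx)$ is
$$\cX_eF(w)=\int_\R F(w\ast te)\,dt.$$
If $1/2\le a\le1$ and $-1/4\le t\le-1/8$, then $\cX_eF(w)=a\,\cA_{ae}F(w\ast te)$. Hence
$$\int_\Sp\|\cX_eF\|_2^2\,de\lesssim\cN(F)^2.$$

For $6\le j\le J$, put $\mu_j=M_{2^{-j}}\cdots M_{2^{-J}}\mu$. These functions are supported in $\cB(0,1/8)$, and $\mu_j(x)\lesssim2^{jQ}\mu(\cB(x,2^{1-j}))$. Consequently
$$\|\mu_j\|_2^2\lesssim2^{jQ}\,(\mu\otimes\mu)\{\delta(x,y)\le2^{2-j}\}\lesssim2^{j(Q-u)}I_u(\mu).$$
Use \eqref{telescope} with $j_0=6$, and Theorem~\ref{thsmooth}. For every $u>0$ and $0<\sigma<1/2$, we obtain
\begin{equation}\label{mainenergy}
\Big(\int_\Sp\|\cX_eM_{2^{-J}}\mu\|_2^2\,de\Big)^{1/2}\lesssim I_u(\mu)^{1/2}\sum_{j=0}^J2^{j(Q-u-2\sigma)/2}.
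\end{equation}
If $u>Q-1$, we can choose $\sigma$ so that the sum is bounded in $J$. For each $e$, the measures $\cX_eM_{2^{-J}}\mu\,dw$ converge weakly to $P_e\mu$. The lower semicontinuity of the $L^2$ norm and Fatou's lemma finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thproj}]
The first item follows from Frostman's lemma, a dilation and Proposition~\ref{propenergy}.

For the second, let $0<u<\dim_HA\le Q-1$. After a dilation, there is a probability measure $\mu$ on $A\cap\cB(0,1/16)$ with $I_u(\mu)<\infty$. For $x$ in its support and $\gamma\in K_{2^{-J}}$, one has $|P_e(x\ast\gamma)-P_e(x)|\lesssim2^{-J}$. With $F=\cX_eM_{2^{-J}}\mu$, this gives
$$(P_e\mu\otimes P_e\mu)\{|w-w'|\le2^{-J}\}\le\iint_{|w-w'|\le C2^{-J}}F(w)F(w')\,dw\,dw'\lesssim2^{-J(d-1)}\|F\|_2^2.$$
By \eqref{mainenergy}, the integral of the left-hand side over $\Sp$ is $\lesssim2^{-J\beta}$, where $\beta=u-(Q-d)-(1-2\sigma)$. For almost every $e$, the Euclidean energies of $P_e\mu$ of all orders less than $\beta$ are therefore finite, so $\dim_EP_e(A)\ge\beta$. Let $u\to\dim_HA$ and $\sigma\to1/2$ along sequences.
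\end{proof}

\subsection{Sections by horizontal lines}
Following Hawkes \cite{Haw} and Peres \cite{Pe}, we bound the dimension of a section from below by showing that it meets a random fractal.

\begin{lemma}\label{lemperc}
Let $\mu$ have compact support $F$ and finite $u$-energy, and let $0<\alpha<u-Q+1$. For almost every $e$, one has $\dim_H(F\cap L_{e,w})\ge\alpha$ for $P_e\mu$-almost every $w$.
\end{lemma}

\begin{proof}
By \cite{HK}, there are $\varrho\in(0,1)$ and nested Borel partitions $(\mathcal D_j)_{j\ge1}$ of $G$ such that each cell of $\mathcal D_j$ has diameter $\lesssim\varrho^j$ and contains a ball of radius $\gtrsim\varrho^j$. Keep each cell of each generation independently with probability $\varrho^\alpha$. Let $\Gamma_j$ be the set of points whose cells of generations $1,\dots,j$ are all kept. The measures $\nu_j=\varrho^{-j\alpha}\one_{\Gamma_j}\mu$ form a martingale, and
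$$\varrho^{-2j\alpha}\,\mathbb P(x,y\in\Gamma_j)\lesssim\delta(x,y)^{-\alpha}\qquad\text{for }x,y\in F.$$
Thus $\mathbb E[\nu_j(F)^2]$ and $\mathbb E[I_{u-\alpha}(\nu_j)]$ are bounded. It follows that $\nu_j$ almost surely converges weakly to a measure $\nu$, that $\mathbb E[\nu]=\mu$, and that $I_{u-\alpha}(\nu)<\infty$ almost surely. Since $u-\alpha>Q-1$, Proposition~\ref{propenergy} and Fubini's theorem show that for almost every $e$, the measure $P_e\nu$ is almost surely absolutely continuous. Fix such a direction $e$.

Let $\Gamma\subset F$ be the support of $\nu$. An open ball of radius $\varrho^j$ meets a bounded number of cells of $\mathcal D_j$, so it meets $\Gamma$ with probability $\lesssim\varrho^{j\alpha}$. Hence any fixed set of dimension less than $\alpha$ almost surely avoids $\Gamma$. Let
$$Z=\{w\in W_e:\dim_H(F\cap L_{e,w})<\alpha\}.$$
This set is Borel, because the Hausdorff contents of the compact sets $F\cap L_{e,w}$ are upper semicontinuous in $w$. Each $w\in Z$ lies almost surely outside $P_e(\Gamma)$. By Fubini's theorem, $|Z\cap P_e(\Gamma)|=0$ almost surely. As $P_e\nu$ is absolutely continuous and carried by $P_e(\Gamma)$, we get $P_e\nu(Z)=0$ almost surely. Taking expectations gives $P_e\mu(Z)=0$.
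\end{proof}

\begin{proof}[Proof of Theorem~\ref{thslice}]
By Lemma~\ref{lemupper}, for every $e$ one has $\dim_H(A\cap L_{e,w})\le s-Q+1$ for almost every $w$. Conversely, let $Q-1<u<s$, and let $\mu$ be a probability measure of finite $u$-energy with compact support in $A$. For almost every $e$, $P_e\mu$ is absolutely continuous. By Lemma~\ref{lemperc}, the essential supremum is then at least $u-Q+1$ for almost every $e$. Letting $u\to s$ proves \eqref{esssup}.

Suppose that $0<\cH^s(A)<\infty$. The upper $s$-density of $\cH^s|_A$ is finite almost everywhere \cite[2.10.19]{Fed}. So $\cH^s|_A$ is a countable sum of measures $\mu$, compactly supported in $A$, with $\mu(\cB(x,r))\le C_\mu r^s$. Each of them has finite $u$-energy for all $u<s$. Therefore, for almost every $e$, the measure $P_e(\cH^s|_A)$ is absolutely continuous and is carried by the set of $w$ such that $\dim_H(A\cap L_{e,w})\ge s-Q+1$. By absolute continuity, the reverse inequality also holds almost everywhere for this measure. Both remaining assertions follow.
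\end{proof}

\begin{proof}[Proof of Corollary~\ref{cormf}]
Fix $h'>0$ and an integer $k$. Consider the points $x$ such that $|f(x\ast y)-P(y)|\le k\|y\|^{h'}$ for $\|y\|<1/k$, for some $P$ of homogeneous degree less than $h'$ with coefficients bounded by $k$. They form a closed set. Hence $h_f$ is a Borel function, and Lemma~\ref{lemupper} and Theorem~\ref{thslice} apply to $E_f(h)$.
\end{proof}

\section{Generalization to H\"ormander vector fields}\label{sechorm}

We now prove Theorem~\ref{thhorm}. We compare the vector fields with a free nilpotent group, in the spirit of Rothschild and Stein \cite{RS}, and use Calder\'on's transference argument \cite{Cal}. The step of the group will be much larger than $\kappa$, which costs nothing in the exponent.

Replace $u$ by $\chi u$, and multiply the $X_i$ by a cutoff function equal to $1$ near the support of $\chi$. We may then assume that the $X_i$ are defined on $\R^n$ and supported in a compact set $\Omega_0$, that $\bar u=\int_\Bq u\,dv$, and that $\|u\|_2+\|v\cdot Xu\|_2\le1$.

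\subsection{Transference}

\begin{lemma}\label{lemtransfer}
Let $0<\sigma<1/2$ and let $p\ge1$ be an integer. For every smooth function $f$, every $|h|\le1$ and every $0<\tau\le1$,
$$\Big|\int(\bar u\circ e^{-hX_i}-\bar u)\,f\,dx\Big|\lesssim\tau^{-1}|h|^\sigma\|f\|_2+\tau^p\|\nabla f\|_\infty .$$
\end{lemma}

\begin{proof}
The claim is trivial if $|h|>\tau$, so assume $|h|\le\tau$. Put $F=f\circ e^{hX_i}-f$, which is supported in $\Omega_0$. The Jacobian of $e^{hX_i}$ is $1+O(h)$, so it suffices to bound $\int\bar uF$.

Let $G$ be the free Carnot group of step $p$ with orthonormal generators $Y_1,\dots,Y_q$. There is a linear map $g\mapsto X_g$ that sends each commutator of the $Y_j$ of length at most $p$ to the same commutator of the $X_j$. Let $\Theta_g$ be the time one flow of $X_g$. It preserves $\Omega_0$, and its Jacobian is comparable to $1$ for bounded $g$. The Campbell--Hausdorff formula for vector fields \cite[Appendix]{NSW} gives
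\begin{equation}\label{BCH}
|\Theta_{g'}(\Theta_gx)-\Theta_{g\ast g'}x|\lesssim\tau^{p+1}\qquad\text{if }\|g\|,\|g'\|\le3\tau.
\end{equation}

For $0<a\le\tau$, $x\in\Omega_0$, $v\in\Bq$ and $g\in G$, define
$$F_a(x,v)=\int_0^aF(\Theta_{tv}x)\,dt,\qquad f_x(g)=f(\Theta_gx)\,\one_{\{\|g\|\le3\tau\}}.$$
If $\|g\|\le\tau$, then \eqref{BCH} gives
$$F_a(\Theta_gx,v)=\int_0^a(R_{hY_i}f_x-f_x)(g\ast tv)\,dt+O\big(\tau^{p+1}\|\nabla f\|_\infty\big).$$
By Theorem~\ref{thsmooth} and a dilation of ratio $a$, the norm of the integral in $L^2(G\times\Bq)$ is $\lesssim a^{1-\sigma}|h|^\sigma\|f_x\|_2\le|h|^\sigma\|f_x\|_2$. Take squares, integrate in $x$ and $v$, and average over $g\in\cB(0,\tau)$. Since $\int_{\Omega_0}\|f_x\|_2^2\,dx\lesssim|\cB(0,\tau)|\,\|f\|_2^2$, we obtain
\begin{equation}\label{Fa}
\|F_a\|_{L^2(\R^n\times\Bq)}\lesssim|h|^\sigma\|f\|_2+\tau^{p+1}\|\nabla f\|_\infty,
\end{equation}
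where $F_a$ is extended by zero and remains smooth. The function $\widetilde F=\tau^{-1}\int_0^\tau F_a\,da$ satisfies the same bound. Since $v\cdot XF_a=F\circ\Theta_{av}-F$, one has $F=\tau^{-1}F_\tau-v\cdot X\widetilde F$. An integration by parts yields
$$\int\bar uF\,dx=\iint\Big(\tau^{-1}uF_\tau+\big(v\cdot Xu+u\operatorname{div}(v\cdot X)\big)\widetilde F\Big)\,dx\,dv,$$
and \eqref{Fa} completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thhorm}}
Let $J_\eta$ be the convolution by an even, compactly supported Euclidean mollifier at a small scale $\eta$. Given $\ep>0$, apply Lemma~\ref{lemtransfer} to $f=J_\eta f_0$ with $\|f_0\|_2=1$, so that $\|\nabla f\|_\infty\lesssim\eta^{-1-n/2}$. Choose $\tau=(\eta|h|)^\ep$ and $p\ge(1+n/2)/\ep$. By duality,
$$\|J_\eta(\bar u\circ e^{hX_i}-\bar u)\|_2\lesssim\eta^{-\ep}|h|^{\sigma-\ep}.$$
By Friedrichs' lemma, $[X_i,J_\eta]$ is bounded on $L^2$ uniformly in $\eta$. By Duhamel's formula, the commutator of $J_\eta$ with the composition by $e^{hX_i}$ then has norm $O(|h|)$. After renaming the exponents, we get, for all $\sigma<1/2$ and $\ep>0$,
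\begin{equation}\label{ueta}
\|(J_\eta\bar u)\circ e^{hX_i}-J_\eta\bar u\|_2\lesssim\eta^{-\ep}|h|^\sigma.
\end{equation}

We now use H\"ormander's estimate \cite[Theorem~4.3]{Ho}. If $\phi$ is smooth and supported in a fixed compact set on which the commutators of length at most $\kappa$ span $\R^n$, and if $\beta<\sigma/\kappa$, then
$$\|\phi\|_{H^\beta}\lesssim\|\phi\|_2+\sum_i\sup_{0<|h|\le1}|h|^{-\sigma}\|\phi\circ e^{hX_i}-\phi\|_2.$$
Hence $\|J_\eta\bar u\|_{H^\beta}\lesssim\eta^{-\ep}$ for all $\beta<1/(2\kappa)$ and $\ep>0$. The multiplier of $J_\eta$ is bounded below on $\{|\xi|\le c/\eta\}$. Summing over dyadic frequencies, we find that $\bar u$ is bounded in $H^\beta$ for every $\beta<1/(2\kappa)$. In particular $\|\bar u-J_\eta\bar u\|_2\lesssim\eta^{1/(4\kappa)}$. Taking $\eta=|h|^{2\kappa}$ in \eqref{ueta} gives
$$\|\bar u\circ e^{hX_i}-\bar u\|_2\lesssim|h|^{\sigma-2\kappa\ep}.$$
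Since $\sigma<1/2$ and $\ep>0$ are arbitrary, the theorem follows.\qed

\subsection{Open problems}\label{secopen}
Our iteration loses an arbitrarily small power. We do not know whether Theorem~\ref{thsmooth} holds with $\sigma=1/2$, or Proposition~\ref{propenergy} with $u=Q-1$, in every Carnot group.

Below the critical dimension, the natural question is whether all Borel sets satisfy
\begin{equation}\label{conjdim}
\dim_HP_e(A)\ge\min(\dim_HA,Q-1)\qquad\text{for almost every }e\in\Sp.
\end{equation}
This was conjectured for the first Heisenberg group in \cite{BDFMT}; see \cite{FO,Ha2} for results in that case. For general groups, it contains the Kakeya problem, which was solved in $\R^3$ in \cite{WZ} and, to our knowledge, remains open in high dimensions. Let $G_n$ be the group of step two with
$$\n_1=\R\times\R^n,\qquad\n_2=\R^n,\qquad[(a,y),(a',y')]=ay'-a'y.$$

\begin{prop}
If \eqref{conjdim} holds in $G_n$, then every bounded subset of $\R^{n+1}$ that contains a unit segment in each direction has Minkowski dimension $n+1$.
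\end{prop}

\begin{proof}
Suppose that such a set has lower Minkowski dimension less than $n+1-c$, with $c>0$. Cut it into finitely many thin horizontal slabs, translate them into a common slab and dilate. We obtain a bounded map $g:[0,1)^n\to\R^n$ such that the $\eta$-neighborhood of $\{(g(t)+vt,v):t\in[0,1)^n,\ 2\le v\le3\}$ has measure $\lesssim\eta^c$ for a sequence of $\eta$ tending to $0$. On each cube of the grid of mesh $\eta$, replace $g$ by one of its values, and call the result $g_\eta$. Along that sequence, the number $N_\eta(v)$ of balls of radius $\eta$ needed to cover $\{g_\eta(t)+vt:t\in[0,1)^n\}$ satisfies
$$\int_2^3N_\eta(v)\,dv\lesssim\eta^{c-n}.$$

Choose a subsequence $(\eta_j)$ and put $y_j(t)=\sum_{i<j}\eta_i\,g_{\eta_i}(\{t/\eta_i\})$, where $\{\cdot\}$ is the fractional part. We take $\eta_1$ small and $\eta_{j+1}\le\eta_j^2$, with a decay so fast that $y_j$ takes at most $\eta_j^{-c/2}$ values. Let $y=\lim y_j$ and
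$$A=\{x(t):t\in[0,1)^n\},\qquad x(t)=\big((1,y(t)),\ t+y(t)/2\big).$$
Write $\Delta$ for increments between $t$ and $t'$. Then $x(t)^{-1}\ast x(t')=((0,\Delta y),\Delta t)$, so $\dim_HA\ge2n$. Also $Q-1=3n\ge2n$.

For $e=(e_0,e')\in\Sp$, put $\theta(e,y)=e_0\langle(1,y),e\rangle$. The first layer of $P_e(x(t))^{-1}\ast P_e(x(t'))$ has norm at most $|\Delta y|$. Its second layer is
$$\Delta t+\theta\Big(e,\frac{y(t)+y(t')}2\Big)\Delta y.$$
Let $\Sp'$ be a small neighborhood of a direction with $e_0^2=2/5$. Uniformly for small $y$, the map $e\mapsto1/\theta(e,y)$ is a submersion from $\Sp'$ into $[2,3]$.

Let $\eta=\eta_j$, and restrict $t$ to one cube of the grid of mesh $\eta$ and to one level set $\{y_j=y^0\}$. Then $|\Delta y|\lesssim\eta$, and the second layer equals
$$\eta\,\Delta\big(\{t/\eta\}+\theta(e,y^0)\,g_\eta(\{t/\eta\})\big)+O(\eta^2).$$
So the projection of this part of $A$ is covered by $N_\eta(1/\theta(e,y^0))$ sets of diameter $\lesssim\eta$. On average over $e\in\Sp'$, the set $P_e(A)$ is thus covered by $\lesssim\eta^{-n}\eta^{-c/2}\eta^{c-n}$ such sets. By Fatou's lemma, $\dim_HP_e(A)\le2n-c/2$ for almost every $e\in\Sp'$. This contradicts \eqref{conjdim}.
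\end{proof}

\end{document}
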